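\documentclass[a4paper]{amsart}
\usepackage{amssymb,a4wide,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\newtheorem{rem}[lem]{Remark}
\newtheorem{quest}[lem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Ricci negative immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Gao--Yau and Lohkamp, negative Ricci curvature puts no restriction on the topology of a manifold of dimension at least three.

We prove that it puts none on its immersions and embeddings either, as soon as the codimension is at least two. Every such immersion into a Riemannian manifold can be deformed, by an arbitrarily $C^0$-small regular homotopy, into one with negative induced Ricci curvature, and embeddings stay embedded. The bounds on dimension and codimension are sharp. The proof rests on an unknotted Ricci negative copy of $\R^n$ in $\R^{n+2}$ whose end is the graph of the Newtonian potential. It does not use the intrinsic theorem, and so reproves it.
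\end{abstract}

\maketitle

\section{Introduction}

A fundamental theorem of Lohkamp \cite{Lo1,Lo2}, preceded in dimension three by Gao--Yau \cite{GY} and Brooks \cite{Br}, provides every manifold of dimension $n\ge3$ with a complete metric of negative Ricci curvature. Once the intrinsic existence problem for a curvature condition is understood, one wants to know in which codimensions a submanifold can satisfy it. Florit and Hanke \cite{FH} studied this for positive scalar curvature. They showed that a closed simply connected manifold of dimension $n\geq5$ with such a metric also has one induced from $\R^{2n+11}$, and they asked whether the curvature condition ever costs more than one dimension beyond the smooth immersion problem. Here we solve the corresponding problem for negative Ricci curvature, for all manifolds and in optimal codimension. Manifolds are smooth, second countable and, unless a boundary is mentioned, without boundary.

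\begin{dfn}
An immersion into a Riemannian manifold, or a submanifold, is \emph{Ricci negative} if the induced metric has negative definite Ricci tensor.
\end{dfn}

Combining Lohkamp's theorem with Nash's \cite{Na} yields Ricci negative embeddings in a codimension that is quadratic in $n$. Our main result says that codimension two is enough, and that the curvature condition then costs nothing.

\begin{thm}\label{main}
Let $f\colon M\to X$ be an immersion of a manifold of dimension $n\ge3$ into a Riemannian manifold of dimension $N\ge n+2$, and let $\kappa,\varepsilon\colon M\to(0,\infty)$ be continuous. Then there is a regular homotopy $f_t$, $t\in[0,1]$, with
\[
f_0=f,\qquad \dist(f_t,f)<\varepsilon,\qquad \Ric_{f_1}\le-\kappa .
\]
If $f$ is an embedding, so is every $f_t$. If $M$ is closed and $\kappa$ is a sufficiently large constant, one can also arrange that the second fundamental form of $f_1$ satisfies $|\alpha|^2\le C\kappa$, with $C$ depending only on $n$ and $N$.
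\end{thm}

Neither dimension bound can be lowered. For $n=2$ the Gauss--Bonnet theorem is an obstruction. A closed hypersurface of Euclidean space has positive curvature at its farthest point from the origin. Codimension one also fails for non-compact $M$: by \cite{BF} no properly immersed hypersurface in a half-space has $\Ric\le-1$, so a hyperplane cannot be approximated. For closed manifolds we obtain a complete answer.

\begin{cor}\label{iff}
A closed manifold of dimension $n\ge3$ has a Ricci negative immersion (embedding) into $\R^N$ if and only if $N\ge n+2$ and it has a smooth immersion (embedding) into $\R^N$.
\end{cor}

\begin{exa}
For $n\ge3$ every knot $S^n\subset\R^{n+2}$, including the trivial one, is isotopic to a Ricci negative one. Every closed $3$-manifold has a Ricci negative embedding into $\R^5$, by \cite{Wa}, and every closed $n$-manifold has one into $\R^{2n}$. For $n\ge4$, Cohen's theorem \cite{Co} gives Ricci negative immersions into $\R^{2n-\beta(n)}$, where $\beta(n)$ counts the ones in the binary expansion of $n$. Thus for $m=2^k\geq2$ the space $\mathbb{C}P^m$ has a Ricci negative immersion into $\R^{4m-1}$, where it has none of positive scalar curvature \cite[Example 1.3]{FH}.
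\end{exa}

\begin{rem}
Take for $X$ the product $M\times\R^2$ with a complete product metric, and let $\varepsilon=1$. Then $f_1$ is proper, and we recover the existence of complete metrics with $\Ric\le-1$. For closed $M$ the last assertion of Theorem \ref{main} recovers, after scaling, Lohkamp's two-sided bounds $-a(n)<\Ric<-b(n)<0$.
\end{rem}

Our construction says nothing about families, which leaves the following problem.

\begin{quest}
Do Ricci negative immersions of closed manifolds satisfy the parametric $h$-principle in the range of Theorem \ref{main}?
\end{quest}

Theorem \ref{main} is deduced from the following local model.

\begin{thm}\label{model}
For each $n\ge3$ there is a smooth Ricci negative submanifold of $\R^n\times\R^2$ which coincides outside a compact set with the graph of $x\mapsto(|x|^{2-n},0)$, and which is carried to the graph of a smooth map $\R^n\to\R^2$ by a compactly supported isotopy.
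\end{thm}

To our knowledge Theorem \ref{main} is new even for $S^3\subset\R^5$. The closest extrinsic results we know are Rozendorn's closed negatively curved surface in $\R^4$ \cite{Ro} and Mohsen's Ricci negative complete intersections of high degree and complex codimension at least two in projective manifolds \cite{Mo}. Neither prescribes the topology. Gromov's $h$-principle for open manifolds \cite{Gr} applies to our condition, but yields neither closed nor complete examples. From Lohkamp we take the plan of building a local model and inserting it along a fine net. His local model and the conformal changes that spread its curvature are intrinsic, and both have to be replaced.

The paper proceeds as follows. Section \ref{graphs} treats graphs of small amplitude. In Section \ref{caps} we show that certain conical singularities along round $(n-2)$-spheres can be removed with negative Ricci curvature, although they carry positive curvature. In Section \ref{ends} we use them to create a Newtonian pole on a parabolic cylinder, and then combine many such poles to get rid of the cylinder. In Section \ref{global} we construct almost harmonic normal fields with poles whose Hessians are uniformly non-degenerate, and we prove Theorems \ref{model} and \ref{main}.

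\section{Graphs of small amplitude}\label{graphs}

Most submanifolds in this paper are graphs of maps with small derivatives. We compute their Ricci curvature to leading order, and introduce a notion that keeps track of the pieces which are not graphs.

\medskip

Throughout, $n\ge3$ and $q=n-2$. We write $x=(x',t)\in\R^{n-1}\times\R$, $r=|x'|$ and $G(x)=|x|^{2-n}$. Balls are closed, and $B_\rho$ is the ball of radius $\rho$ about $0$. The letters $c,C$ denote positive constants which may change from line to line.

For a map $u=(u^1,\dots,u^m)$ from a domain in $\R^n$ to $\R^m$ put
\[
Q(u)=\sum_a\big(\Delta u^a\,\nabla^2u^a-(\nabla^2u^a)^2\big).
\]
By the Gauss equation, the graph of $su$ has
\begin{equation}\label{small}
\Ric=s^2Q(u)+O(s^4),
\end{equation}
with an error controlled by the first and second derivatives of $u$. So if $Q(u)<0$ on a compact set, the graph of $su$ is Ricci negative over this set for small $s>0$. If also $u_s\to u$ in $C^2$ there, the graphs of $su_s$ and $su$ can be joined by a cut-off function without losing this property. Note that $Q(G)=-(\nabla^2G)^2\le-q^2|x|^{-2n}$.

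\begin{lem}\label{algebra}
\begin{enumerate}[(i)]
\item For unit vectors $Y$ we have
\[
Q(u)(Y,Y)\le\big(|\Delta u|-|\nabla^2u(Y,\cdot)|\big)\,|\nabla^2u(Y,\cdot)|\le\tfrac14|\Delta u|^2 .
\]
\item The quadratic expression $A\mapsto(\tr A)A-A^2$ vanishes on symmetric matrices of rank one. For real functions $\varphi(t)$ and $\psi(x)$,
\[
Q(\varphi+\psi)=\varphi''\LL\psi+Q(\psi),\qquad\text{where }\ \LL\psi=\nabla^2_{x'}\psi+(\Delta_{x'}\psi)\,dt^2 .
\]
\item Let $u$ be a real function of $\zeta=(r,t)$, and put $A=\nabla_\zeta^2u$ and $\mu=u_r/r$. Then $Q(u)$ splits into a \emph{planar block} on the span of $\partial_r,\partial_t$ and a scalar \emph{spherical block} on its orthogonal complement. They are
\[
(\det A)I+q\mu A\qquad\text{and}\qquad \mu\big(\tr A+(q-1)\mu\big)=\mu\Delta u-\mu^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is the Cauchy--Schwarz inequality, and (ii) follows by expanding. For (iii) use $\nabla^2u=A\oplus\mu I_q$ and $A^2=(\tr A)A-(\det A)I$.
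\end{proof}

Let $v$ be smooth on a ball of radius $\rho$, with first Taylor polynomial $l$ at the centre. To \emph{flatten} $v$ means to replace it by $l+\chi(v-l)$, where $\chi$ is a radial cut-off which equals $1$ near the boundary and vanishes on a smaller concentric ball. If the ratio of the radii is fixed and $|\nabla^2v|\le\delta$, the new Hessian is bounded by $C\delta$ and the gradient changes by at most $C\rho\delta$.

\begin{dfn}
Let $u$ be an $\R^2$-valued map defined near the boundary of a ball $B\subset\R^n$, with $Q(u)<0$ there. We say that $u$ \emph{can be filled over} $B$ if there are a smooth map $\bar u\colon B\to\R^2$, equal to $u$ near $\partial B$, and a compact set $Z\subset\operatorname{int}B\times\R^2$ with the following property. For all small $s>0$ some isotopy supported in $Z$ carries the graph of $s\bar u$ to a Ricci negative submanifold.
\end{dfn}

Since graphs with the same boundary germ are isotopic, the choice of $\bar u$ is irrelevant.

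\begin{lem}\label{fill}
\begin{enumerate}[(i)]
\item If $u$ can be filled over finitely many disjoint balls in $\operatorname{int}B$, and $Q(u)<0$ on the rest of $B$, then $u$ can be filled over $B$.
\item Suppose that $u$ can be filled over $B_7$ and that $Q(u)<0$ for $7\le|x|\le8$. Then there is $\delta_0>0$ such that $\lambda^2u(\cdot/\lambda)+v$ can be filled over $B_{8\lambda}$ whenever $\lambda>0$ and $v$ is smooth on $B_{8\lambda}$ with $|\nabla^2v|\le\delta_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{small}. In (ii) we may take $\lambda=1$ by scaling. Flatten $v$ so that it equals an affine map $l$ on $B_{7.5}$. For small $\delta_0$ this keeps $Q(u+v)<0$ on $7\le|x|\le8$. Choose rigid motions $T_s$, smooth in $s$, with $T_0=\mathrm{id}$ and $T_s(x,0)=(x,sl(x))+O(s^2)$. They carry the graph of $s\bar u$ to the graph of $s(\bar u+l+O(s))$. Apply $T_s$ to the filled graph, and join the result to the graph of $s(u+l)$ over $7\le|x|\le7.25$.
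\end{proof}

\section{Local deformation I: Capping conical rings}\label{caps}

In this section we remove conical singularities from $\mathrm O(n-1)$-invariant submanifolds. The tip of the cone is pulled out to a thin finger, which runs almost to the axis of symmetry and closes up there like the Riemannian Schwarzschild metric.

\medskip

Let $b$ be the first coordinate on $\R^4$ and $e_b$ the first basis vector. A surface $\Sigma\subset\{b>0\}$ generates the submanifold
\[
\hat\Sigma=\{(b\omega,\xi)\mid(b,\xi)\in\Sigma,\ \omega\in S^q\}\subset\R^{n-1}\times\R^3 ,
\]
with metric $g_\Sigma+b^2g_{S^q}$. Let $K$, $\alpha$ and $H=\tr\alpha$ be the Gauss curvature, second fundamental form and mean curvature vector of $\Sigma$. Since $\nabla^2b=\langle\alpha,e_b\rangle$, the Ricci tensor of $\hat\Sigma$ has the two blocks
\begin{equation}\label{warp}
Kg_\Sigma-\frac qb\langle\alpha,e_b\rangle\qquad\text{and}\qquad-\frac1b\langle H,e_b\rangle+\frac{q-1}{b^2}\,|e_b^\perp|^2 .
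\end{equation}

\begin{dfn}
We call $\Sigma$ \emph{good} if $\hat\Sigma$ is Ricci negative. A surface in $\R^4$ is a \emph{saddle} if $K<0$ and $\langle H,e_b\rangle>0$.
\end{dfn}

Goodness is preserved by dilations about $0$ and by translations orthogonal to $e_b$. By \eqref{warp}, a compact saddle becomes good when it is translated far enough in the direction $e_b$. Equivalently, all sufficiently small homothetic copies of it near a given point of $\{b>0\}$ are good.

Let $P\subset\R^4$ be a plane and $v\perp P$ a unit vector. A surface is \emph{rotational of type} $(P,v)$ if it has the form
\begin{equation}\label{rot}
\{x_0+y+h(d)v\mid y\in P,\ d=|y|\in I\}
\end{equation}
for an interval $I$ and a function with $h'>0$. Put $S=h'/\sqrt{1+h'^2}$ and $\dot S=d\cdot S'(d)$. The surface lies in a $3$-space, where it has unit normal $\nu=\sqrt{1-S^2}\,v-Sy/d$ and principal curvatures $S/d$ and $\dot S/d$.

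\begin{lem}\label{rotlem}
\begin{enumerate}[(i)]
\item If $S<\langle v,e_b\rangle$, then
\[
\langle\nu,e_b\rangle\ge\sqrt{1-S^2}\,\langle v,e_b\rangle-S\sqrt{1-\langle v,e_b\rangle^2}>0 ,
\]
and \eqref{rot} is a saddle if and only if $-S<\dot S<0$.
\item The surface \eqref{rot} is good if
\[
-S/2\le\dot S<0,\qquad\langle\nu,e_b\rangle>0,\qquad bS\langle\nu,e_b\rangle>2qd\,|e_b^\perp|^2 .
\]
\item Suppose that two rotational annuli of the same type satisfy $-S<\dot S<0$, and that $S$ is larger on the outer boundary of the first than on the inner boundary of the second. Then every sufficiently small homothetic copy of the first, suitably translated, can be joined to the second by a rotational annulus with $-S<\dot S<0$. The same holds for the condition $-S/2\le\dot S<0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $K=S\dot S/d^2$ and $H=(S+\dot S)\nu/d$, which gives (i). In (ii) the second block of \eqref{warp} is negative because $S+\dot S\ge S/2$. The first is negative provided $bS>qd\langle\nu,e_b\rangle$, and this holds because $\langle\nu,e_b\rangle\le|e_b^\perp|$. For (iii) one has to extend $\log S$, as a function of $\log d$, over a long interval with derivative in $(-1,0)$ or $[-1/2,0)$. This is possible since the required total decrease is positive and fixed. Then $h$ is found by integration.
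\end{proof}

\begin{dfn}
A point $x_0\in\{b>0\}$ of a surface is a \emph{tame cone point} if near $x_0$ the surface is given by \eqref{rot}, where $h(0)=0$, $h$ is smooth for $d>0$, and
\[
-S/2\le\dot S<0,\qquad S_0:=\lim_{d\to0}S<\langle v,e_b\rangle .
\]
\end{dfn}

The next two lemmas supply the pieces of the cap. For the first, fix a unit vector $e_z\perp e_b$ and let $E=\{e_b,e_z\}^\perp$. A curve $(a,b,z)(\tau)$ generates the surface $\{be_b+ze_z+y\mid y\in E,\ |y|=a\}$. If $\tau$ is arc length, the Ricci eigenvalues \eqref{warp} are
\begin{equation}\label{doubly}
-\frac{a''}a-q\frac{b''}b,\qquad-\frac{a''}a-q\frac{a'b'}{ab},\qquad-\frac{b''}b-\frac{a'b'}{ab}+(q-1)\frac{1-b'^2}{b^2}.
\end{equation}
The \emph{flare} is the surface generated by
\[
a=1+\tau^2/4,\qquad b=\int_0^\tau\sqrt{1-\sigma^2/4}\,d\sigma,\qquad z=0,\qquad 0<\tau\le1/2 .
\]
It is rotational of type $(E,e_b)$ with $S=b'$, which tends to $1$ as $\tau\to0$. It is a saddle, since $K=-1/(2a)$ and $b'\Delta b=a'(b'^2/a-1/2)>0$.

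\begin{lem}[Fingers]\label{finger}
Let $0<\tau_1\le1/2$. For every sufficiently large $L$ there is a curve $(a,b,z)$ generating a smooth good disc with the following properties.
\begin{enumerate}[(i)]
\item Near its boundary it is the part of the flare near $\tau=\tau_1$, translated by $Le_b$.
\item From the centre to the boundary, $b$ is strictly increasing and $z$ is non-decreasing.
\item It lies within distance $o(L)$ of the segment $[0,L]e_b$ as $L\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b_1$ be large. On $[1,b_1]$ consider
\[
V=V_0+\delta(\sqrt b-1),\qquad V_0=\begin{cases}1-b^{1-q}&\text{if }q\ge2,\\ \log b\,/(1+\log b_1)&\text{if }q=1,\end{cases}
\]
and put $\Phi=1-V-(V_b/V_b(1))^2$, so that $\Phi(1)=0$. For $\delta=0$ we have $\Phi_b(1)>0$ and $\Phi>0$ on $(1,b_1]$. Indeed, $\Phi=b^{1-q}-b^{-2q}$ if $q\ge2$. If $q=1$, then $\Phi=1-V_0-b^{-2}$ is concave in $\log b$ and positive at $b_1$. Choose $\delta>0$, continuously in $b_1$, so small that these two properties persist.

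Solve $b''=V_b/2$ with $b(0)=1$ and $b'(0)=0$, so that $b'^2=V$. Put $a=2b'/V_b(1)$ and $z'=\sqrt\Phi$. Then $a'^2+b'^2+z'^2=1$ and $a'>0$. At $\tau=0$ the function $a$ is odd with $a'=1$, while $b$ and $z$ extend as smooth even functions. Hence the curve generates a smooth disc. The eigenvalues \eqref{doubly} become
\[
-\frac{(b^qV_b)_b}{2b^q}\quad\text{(twice)}\qquad\text{and}\qquad\frac{(b^{q-1}(1-V))_b}{b^q},
\]
and these are negative on $[1,b_1]$ because $\delta>0$.

Let $b_1\to\infty$. At the end point $b=b_1$ we have $b'\to1$, hence $a',z'\to0$, and $a\le2/(V_0)_b(1)=o(b_1)$. The length of the curve is at most $\int_1^{b_1}V_0^{-1/2}db=b_1+o(b_1)$, so it stays within $o(b_1)$ of a segment in direction $e_b$. Rescale so that $a=1$ at the end point. There $b$ takes a value $L$ which is continuous in $b_1$ and tends to infinity. Thus all large $L$ occur.

Restart $\tau$ at the end point, and continue the curve in a $C^1$ manner for $0\le\tau\le\tau_1$ by
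\[
a''=1/2,\qquad z''=-z',\qquad b'=\sqrt{1-a'^2-z'^2}.
\]
As $L\to\infty$ this arc converges smoothly, up to translation, to the profile of the flare. In particular $b'^2/a\ge3/4$ for large $L$. The first two expressions in \eqref{doubly} are negative for large $L$. The third, multiplied by $-bb'$, equals
\[
a'\Big(\frac{b'^2}a-\frac12\Big)+z'^2-(q-1)\frac{b'}b\,(a'^2+z'^2)\ge\Big(\frac14-\frac{q-1}b\Big)(a'^2+z'^2)>0 .
\]
For a given $1$-jet of the curve, the Ricci tensor is an affine function of its second derivative. So mollifying at the junction preserves goodness, as well as $b',z'>0$. Finally, on $[\tau_1/2,\tau_1]$ cut off $z'$ to zero and interpolate $(a,b)$ to the translated flare. For large $L$ this part is $C^2$-close to a fixed compact saddle far from $\{b=0\}$, so it is good. A translation along $e_z$ achieves (i).
\end{proof}

The second lemma turns the axis of the finger into that of a given cone. As in the local flexibility lemma of B\"ar and Hanke \cite{BH}, the change is spread over a long logarithmic scale.

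\begin{lem}[Turning the axis]\label{turn}
Let $P\perp v$ and $0<S_0<\langle v,e_b\rangle$, and assume $E\perp v$. There is a saddle annulus $T\subset\R^4$ which is a union of round circles, one on each sphere about $0$ with radius in some interval, and which has the following properties.
\begin{enumerate}[(i)]
\item It is rotational of type $(E,e_b)$ near its inner boundary and of type $(P,v)$ near its outer boundary, with both axes through $0$.
\item On the outer boundary, $-S/2\le\dot S<0$ and $S_0<S<\langle v,e_b\rangle$.
\item The function $\langle\cdot,v\rangle$ is positive on $T$ and minimal exactly on the inner boundary.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\vartheta$ be the angle between $v$ and $e_b$. Choose $\rho_1\in(\vartheta,\pi/2)$ with $\cos\rho_1>S_0$, and $\rho_0\in(0,\rho_1-\vartheta)$. Let $\rho(\tau)$, $0\le\tau\le1$, run affinely from $\rho_0$ to $\rho_1$. Choose a path $R_\tau\in\mathrm{SO}(4)$, constant near both ends, with $R_0=I$ and $R_1E=P$, such that $v_\tau=R_\tau e_b$ moves along the shortest arc from $e_b$ to $v$ with speed less than $\rho'$. This is possible since the stabilizer of $v$ is connected and acts transitively on the planes in $v^\perp$. We have
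\begin{equation}\label{angles}
\angle(v_\tau,e_b)<\rho(\tau),\qquad\angle(v_\tau,v)+\rho(\tau)\le\rho_1 .
\end{equation}
Let $y_\tau(\theta)$ be the image under $R_\tau$ of the unit circle of $E$, parametrized by arc length, and put
\[
\gamma=\cos\rho\,v_\tau+\sin\rho\,y_\tau,\qquad\nu=\sin\rho\,v_\tau-\cos\rho\,y_\tau .
\]
For small $\eta>0$ let $T$ be parametrized by $W(\sigma,\theta)=e^\sigma\gamma(\eta\sigma,\theta)$ with $0\le\sigma\le1/\eta$. The normal components of the second derivatives are
\[
W_{\sigma\sigma}^\perp=e^\sigma\big(\eta\,(\partial_\tau\gamma)^\perp+O(\eta^2)\big),\qquad W_{\sigma\theta}^\perp=e^\sigma O(\eta),\qquad W_{\theta\theta}^\perp=e^\sigma\big(\sin\rho\cos\rho\,\nu+O(\eta)\big).
\]
Therefore
\[
e^\sigma H=\cot\rho\;\nu+O(\eta),\qquad e^{2\sigma}K=\eta\cot\rho\,\langle\partial_\tau\gamma,\nu\rangle+O(\eta^2).
\]
Now $\langle\partial_\tau\gamma,\nu\rangle=-\rho'-\langle\partial_\tau v_\tau,y_\tau\rangle<0$, and $\langle\nu,e_b\rangle>0$ by \eqref{angles}. So $T$ is a saddle for small $\eta$, and (i) is clear. At the outer boundary $S=\cos\rho_1+O(\eta)$ and $\dot S=O(\eta)$, while $\dot S<0$ because $K<0$. This gives (ii). By \eqref{angles} we have $\langle\gamma,v\rangle\ge\cos\rho_1$, so $\langle W,v\rangle$ is positive and strictly increasing in $\sigma$. It is constant on the inner boundary because $E\perp v$, and (iii) follows.
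\end{proof}

\begin{prop}[Capping]\label{cap}
Let $\hat\Sigma\subset\R^{n+2}$ be a compact embedded $\mathrm O(n-1)$-invariant submanifold with boundary. Suppose that it is smooth and Ricci negative except along finitely many interior spheres, which correspond to tame cone points of its profile $\Sigma$. Then the submanifold obtained by rounding off the cone points can be carried to a smooth Ricci negative one by an isotopy supported in any given neighbourhood of the flat $(n-1)$-discs spanned by these spheres.
\end{prop}

\begin{proof}
We treat the cone points one at a time. Let $x_0$ be one of them, with data $P,v,S_0$, and let $\Gamma$ be the segment from $x_0$ in direction $-e_b$ to $\{b=0\}$. We call $\langle\cdot-x_0,v\rangle$ the height.

We may assume $\Gamma\cap\Sigma=\{x_0\}$. To see this, let $D$ be a small rotational neighbourhood of $x_0$ in $\Sigma$. Translate its inner half by a small vector orthogonal to $e_b$, and interpolate in its outer half. This preserves goodness. The projection of $\overline{\Sigma\setminus D}$ along $e_b$ has measure zero in $\R^3$, so for almost every translation the new segment misses this set. It also misses $D\setminus\{x_0\}$, where the height is positive. Now choose a thin convex neighbourhood $U$ of $\Gamma$ which meets $\Sigma$ only in the rotational part around $x_0$.

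Choose $e_z\perp e_b$ such that $v$ is a non-negative combination of $e_b$ and $e_z$. Then $E\perp v$. Let $T$ be given by Lemma \ref{turn}. For small $\tau_1$, Lemma \ref{rotlem}(iii) joins a small copy of the flare near $\tau_1$ to the inner boundary of $T$. Call the resulting compact saddle $T'$.

Remove the part $d<d_*$ from the cone, with $d_*$ small. By Lemma \ref{rotlem}(iii) we can join a copy of $T'$, scaled by any small $\lambda>0$, to the remaining surface through a rotational annulus with $-S/2\le\dot S<0$. All of this lies within $O(d_*)$ of $x_0$. On the new annulus $S$ stays in a compact subinterval of $(0,\langle v,e_b\rangle)$ that is independent of $d_*$ and $\lambda$. So the annulus is good for small $d_*$, by Lemma \ref{rotlem}(i) and (ii). The copy of $T'$ is good for small $\lambda$. Its distance from $\{b=0\}$, divided by the scale of its flare, tends to infinity as $\lambda\to0$. Hence we can close it with a scaled and translated finger from Lemma \ref{finger}. For small $d_*$ and $\lambda$ the whole new disc lies in $U$.

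The new disc and the rest of the rotational part are swept out by round circles, which we order starting from the centre of the finger. We claim that the flat disc spanned by any circle before $d=d_*$ misses all later circles. The circles before $T$ lie at constant, strictly increasing heights, and all further circles lie higher by Lemma \ref{turn}(iii). From $T$ on, the circles lie on concentric spheres of strictly increasing radii. This proves the claim, and shows that the new surface is embedded.

Now replace everything before a given circle by the flat disc it spans, round the corner, and let the circle run up to $d=d_*$. This is an isotopy in $U\cap\{b>0\}$ from the new surface to the rounded cone. It generates an isotopy of submanifolds, which extends to the required ambient one.
\end{proof}

\begin{rem}
For $q\ge2$ and $\delta=0$ the first part of the finger is the Ricci flat Schwarzschild metric in its codimension two embedding; see \cite{DOV}. Closing up tubes by warped products of negative Ricci curvature goes back to \cite{GY,Br}.
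\end{rem}

\section{Local deformation II: Newtonian ends}\label{ends}

The purpose of this section is to fill in the pole of the Newtonian potential. Integration by parts gives $\int Q(u)=0$ for compactly supported smooth $u$, so negative curvature on a graph has to be balanced by positive curvature. We concentrate the latter in tame cones and remove it by Proposition \ref{cap}. This is first done on a parabolic cylinder.

\begin{prop}[A pole on a cylinder]\label{cylinder}
There is $\Lambda>0$ such that $(G,\Lambda t^2/2)$ can be filled over $B_7$.
\end{prop}

\begin{proof}
\emph{Step 1: a singular map.} All functions will depend only on $\zeta=(r,t)$. Fix the following smooth functions:
\begin{itemize}
\item a radial function $\bar G$ on $\R^n$, equal to $G$ for $|x|\ge1/2$;
\item a cut-off $\chi_1(t)\geq0$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$;
\item a radial cut-off $\chi_2$, equal to $1$ on $B_5$ and supported in $B_6$;
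\item a cut-off $\chi_3(\zeta)$, equal to $1$ near $\{r=1,\ |t|\le3\}$ and supported in $\{|r-1|<1/4,\ |t|<4\}$;
\item a non-decreasing function $\theta$ with $\theta(y)=0$ for $y\le-1$ and $\theta(y)=y$ for $y\ge1$;
\item a function $\phi(d)$ on $(0,\infty)$ with $\phi'>0$ and $\phi=\log$ on $[3,\infty)$, such that $d\phi''/\phi'$ takes values in $[-1,0)$ and equals $-d/4$ on $(0,2]$.
\end{itemize}
Then $\phi'$ is bounded, and bounded away from zero on $(0,3]$. As a radial function on the punctured plane, $\phi$ satisfies $\det\nabla^2\phi<0$ and $\Delta\phi\ge0$, with $\Delta\phi>0$ for $d\le2$. Choose $c_1>0$ with $Q(\bar G)\le c_1$, and $c_2>0$ so small that $Q(G)-c_2\LL(\chi_2r^2)<0$ for $5\le|x|\le7$.

For a large integer $k$ let $\epsilon=k^{-7}$ and $\zeta_j=(1,jk^{-6})$ for $|j|\le3k^6$. Define $u=(u^1,u^2)$ by
\begin{align*}
u^1&=\bar G+U,& U&=k^{-8}\chi_3\sum_j\phi\big(|\zeta-\zeta_j|/\epsilon\big),\\
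u^2&=k^4t^2/2+k^{-4}\psi,&\psi&=c_1\chi_1(t)\,\epsilon\,\theta\big((1-r^2)/\epsilon\big)-c_2\chi_2r^2 .
\end{align*}
Outside $B_6$ this is $(G,\Lambda t^2/2)$ with $\Lambda=k^4$. Let $d$ be the distance from $\zeta$ to the nearest $\zeta_j$. We call $\{d\le3\epsilon\}$ the \emph{cores} and $\{|r-1|\le\epsilon,\ |t|\le2\}$ the \emph{wall}. Asymptotic notation refers to $k\to\infty$.

\smallskip
\emph{Step 2: $Q(u)<0$ on $B_7\cap\{d\ge\epsilon\}$.} We have $\nabla^2\psi=O(k^7)\,dr^2+O(1)$, so Lemma \ref{algebra}(ii) gives
\[
Q(u^2)=\LL\psi+k^{-8}Q(\psi)=\LL\psi+o(1).
\]
On $B_{1/2}$ we have $\LL\psi\le-2c_1$, and on $B_5$ outside the wall $\LL\psi\le-2c_2$. On the wall the spherical block of $\LL\psi$ is $\psi_r/r\le-2c_2$ and its planar block is $O(k^7)$. In particular $Q(u)<0$ on $B_{1/2}$ and for $5\le|x|\le7$, where $U=0$.

Let $1/2\le|x|\le5$. The nearest term contributes $O(k^{-1})$ to $\nabla U$, and the others contribute $O(k^{-2}\log k)$. Where $\chi_3$ is not locally constant, $U$ is $o(1)$ in $C^2$. Each term of the sum is harmonic in $\zeta$ outside its core and subharmonic inside. Hence
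\[
\nabla U=o(1),\qquad\Delta u^1\ge-o(1),\qquad\Delta u^1=o(1)\ \text{ outside the cores}.
\]
Outside the wall and the cores, Lemma \ref{algebra}(i) now gives $Q(u)\le-2c_2+o(1)<0$.

On the wall and the cores we use Lemma \ref{algebra}(iii), with $A$ and $\mu$ referring to $u^1$. Here $\mu=G_r/r+o(1)$ lies between two negative constants. The spherical block of $Q(u)$ is therefore at most
\[
\mu\Delta u^1-2c_2+o(1)\le-2c_2+o(1)<0 .
\]
On the wall outside the cores, $|r-1|\le|\zeta-\zeta_j|/3$ for all $j$, so that
\[
\partial_r^2\log|\zeta-\zeta_j|\ge\tfrac79\,|\zeta-\zeta_j|^{-2}.
\]
Since $d\le k^{-6}$, the trace-free matrix $\nabla^2_\zeta U$ has norm at least $ck^4$. As $A=\nabla_\zeta^2U+O(1)$, the planar block of $Q(u^1)$ is at most $-ck^8$. For $\epsilon\le d\le3\epsilon$ we have
\begin{equation}\label{core}
A=k^6\,(\nabla^2\phi)\big((\zeta-\zeta_j)/\epsilon\big)+O(k^4),
\end{equation}
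so this block is at most $-ck^{12}$. In both cases it dominates the planar block $O(k^7)$ of $Q(u^2)$.

\smallskip
\emph{Step 3: a normal form in the cores.} Put $h(d)=k^{-8}(\phi(d/\epsilon)-\phi(0))$. On the disc $|\zeta-\zeta_j|\le2\epsilon$ we have $u=(h(d),0)+w$, with $w$ smooth and $\nabla_\zeta^2w=O(k^4)$. Flatten $w$, as a function of $\zeta$, so that it equals an affine map $l_j$ for $d\le3\epsilon/2$. This changes first derivatives by $o(1)$. Afterwards \eqref{core} still holds, and $\nabla^2_\zeta u^2=O(k^4)$ and $\partial_ru^2=o(1)$. So for $\epsilon\le d\le2\epsilon$ the planar block of $Q(u)$ is at most $-ck^{12}$. The spherical block is at most $-ck^6$, because $\Delta\phi>0$ on $[1,2]$. Thus $Q(u)<0$ still holds on $B_7\cap\{d\ge\epsilon\}$. Moreover
\[
\partial_rl_j^1\le-c,\qquad|\partial_rl_j|\le C,\qquad ck^{-1}\le h'\le Ck^{-1}\ \text{ on }(0,2\epsilon].
\]

\smallskip
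\emph{Step 4: tame cones.} Let $s>0$ be small depending on $k$. The profile of the graph of $su$ is a surface in $\R^4$, with $b=r$. Let $x_0=(\zeta_j,sl_j(\zeta_j))$, let $P$ be the graph of the linear part of $sl_j$, and let $v$ be the unit normal of $P$ nearest to the positive $u^1$-axis. Consider the rotational surface
\[
\{x_0+y+s\,h(|y|)\,v\mid y\in P,\ |y|\le2\epsilon\}.
\]
It satisfies $-S/2\le\dot S<0$, since $d\,h''/h'\in[-1/2,0)$. Furthermore $\langle v,e_b\rangle=-s\,\partial_rl_j^1+O(s^2)$ and $S=sh'+O(s^3)$. Hence, with constants independent of $k$,
\[
S_0<\langle v,e_b\rangle,\qquad\langle\nu,e_b\rangle\ge cs,\qquad|e_b^\perp|\le Cs,\qquad S/|y|\ge csk^6 .
\]
We now fix a large $k$. By Lemma \ref{rotlem}(ii) this surface is good, and $x_0$ is a tame cone point. The surface is a graph over the $\zeta$-plane. Over $\epsilon\le d\le3\epsilon/2$ it is the graph of $su_s$, where $u_s\to u$ in $C^2$ as $s\to0$, so we can join it there to the graph of $su$.

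Doing this for every $j$ gives a graph over $B_7$ which is Ricci negative except for finitely many tame cones. Rounding them off yields a smooth graph, and the flat discs they span lie in a fixed compact subset of $\operatorname{int}B_7\times\R^2$. Proposition \ref{cap} finishes the proof.
\end{proof}

It remains to dispose of the cylinder. We replace it by a corrugation, in the spirit of Kuiper \cite{Ku}. A corrugation can be switched off over a ball of radius $R$ at a cost of order $1/R$, and the poles that fit into this ball more than pay for it.

\begin{prop}[A pole on a plane]\label{plane}
There is $c_*>0$ such that $(c_*G,0)$ can be filled over some ball centred at $0$.
\end{prop}

\begin{proof}
Let $\Lambda$ be as in Proposition \ref{cylinder}. Choose smooth functions $\varphi,\beta\colon\R\to\R$ which change sign under $t\mapsto t+1/2$ and have these properties:
\begin{itemize}
\item $\varphi''\ge0$ on $[-\frac14,\frac14]$, $\varphi''=\Lambda$ on $[-\frac18,\frac18]$, and $\varphi''=0$ near $\pm\frac14$;
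\item $\beta<0$ on $(-\frac14,\frac14)$, and $\beta$ is affine on $[\frac18,\frac38]$.
\end{itemize}
Both are periodic. Put $h=\beta(t)r^2+\gamma(t)$, where $\gamma''=-2(n-1)\beta$. Then $h$ is harmonic on the union $\mathcal S$ of the slabs $\dist(t,\frac14+\frac12\Z)\le\frac18$. Outside $\mathcal S$ we have $|\varphi''|=\Lambda$. On the support of $\varphi''$ the function $\beta$ is bounded away from zero and has the opposite sign. So for every sufficiently small quadratic form $p$,
\begin{equation}\label{slabs}
\varphi''\LL(h+p)\le-c\,|\varphi''| .
\end{equation}

For large $R$ let $F=\Z^n\cap B_R$ and $\lambda^n=R^{-1/4}$, and put
\[
z_1=\lambda^n\sum_{y\in F}G(\cdot-y),\qquad z_0=\lambda^n|F|\,G .
\]
Let $\chi(x)=\chi_0(|x|/(m_0R))$, where $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$. We consider
\[
u^1=z_0+\chi\,(z_1-z_0+p_1),\qquad u^2=\chi\,\big(\varphi+\epsilon(h+p_2)\big).
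\]
We choose first the large constant $m_0$, then $R$, then small harmonic quadratic forms $p_1,p_2$, and finally a small $\epsilon>0$. Outside $B_{2m_0R}$ we have $u=(z_0,0)$.

Consider the shell $m_0R\le|x|\le2m_0R$, at first with $p_1=0$ and $\epsilon=0$. There
\[
|\nabla^2(u^1-z_0)|\le Cm_0^{-1}\lambda^n|F|\,|x|^{-n}.
\]
Fix $m_0$ large, depending only on $n$. Since $|F|\ge cR^n$, we get $Q(u^1)\le-c\lambda^{2n}=-cR^{-1/2}$. On the other hand $\nabla^2u^2=\chi\varphi''dt^2+O(1/R)$, so $Q(u^2)=O(1/R)$. Hence $Q(u)<0$ on the shell for large $R$, and this persists for small $p_1$ and $\epsilon$.

Next let $y\in F$ and $8\lambda\le1/8$. In coordinates centred at $y$, we have on $B_{8\lambda}$
\[
u=(\lambda^nG,\Lambda t^2/2)+v ,
\]
where $v$ is smooth. If $p_1=0$ and $\epsilon=0$, then $|\nabla^2v|\le C\lambda^n\log R$. So for large $R$ and small $p_1,\epsilon$, Proposition \ref{cylinder} and Lemma \ref{fill}(ii) show that $u$ can be filled over this ball.

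Finally consider $B_{m_0R}\setminus F$. The map
\[
(x,Y,p_1,p_2)\longmapsto\big(\nabla^2(z_1+p_1)(x)Y,\ \nabla^2(h+p_2)(x)Y\big)\in\R^{2n},\qquad|Y|=1,
\]
is a submersion, and $(x,Y)$ ranges over a manifold of dimension $2n-1$. By Sard's theorem we can choose $p_1,p_2$ arbitrarily small so that the two Hessians never have a common kernel. We have
\[
Q(u)=-\big(\nabla^2(z_1+p_1)\big)^2+\epsilon\,\varphi''\LL(h+p_2)+\epsilon^2Q(h+p_2).
\]
On $\mathcal S$ the last term is $-\epsilon^2(\nabla^2(h+p_2))^2$, so $Q(u)<0$ by \eqref{slabs}. Outside $\mathcal S$ we get $Q(u)\le-c\epsilon+O(\epsilon^2)<0$ for small $\epsilon$. By Lemma \ref{fill}(i), $u$ can be filled over $B_{3m_0R}$.
\end{proof}

\section{Extrinsic Ricci negative gluing}\label{global}

We now distribute poles over an arbitrary submanifold, so that their field dominates the original second fundamental form. By Lemma \ref{algebra}(i), a harmonic map has $Q<0$ wherever its Hessian has no kernel. In codimension at least two this holds generically, but we need it uniformly in the number of poles. Mohsen \cite{Mo} meets the same problem in the complex setting and solves it by the method of Donaldson \cite{Do}. We use instead the Lov\'asz local lemma \cite{EL}: if finitely many events have probability at most $p$ each, if each is mutually independent of all but at most $D\geq1$ of the others, and if $4pD\le1$, then with positive probability none of them occurs.

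\medskip

We begin with clusters of poles whose fields decay quickly.

\begin{lem}\label{cloud}
There are a finite set $F\subset B_{1/10}$ and a linear space $\mathcal E$ of functions $\psi=\sum_{y\in F}c_yG(\cdot-y)$ with the following properties.
\begin{enumerate}[(i)]
\item $|\nabla^j\psi(x)|\le C\max_y|c_y|\,|x|^{1-2n-j}$ for $|x|\ge1/2$ and $j\le3$.
\item For $1/2\le|x|\le4$, every trace-free symmetric matrix equals $\nabla^2\psi(x)$ for some $\psi\in\mathcal E$.
\item No coefficient $c_y$ vanishes identically on $\mathcal E$.
\end{enumerate}
\end{lem}

\begin{proof}
For any finite $F$, define $\mathcal E_F$ by requiring $\sum c_yp(y)=0$ for all polynomials $p$ of degree at most $n$. Taylor's formula gives (i). Fix $x$ as in (ii), and suppose that a trace-free $A$ is orthogonal to $\nabla^2\psi(x)$ for all $F$ and all $\psi\in\mathcal E_F$. Then
\[
y\longmapsto\langle A,\nabla^2G(x-y)\rangle=nq\,A(x-y,x-y)\,|x-y|^{-n-2}
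\]
agrees with a polynomial on $B_{1/10}$, and by analyticity on $\R^n\setminus\{x\}$. Since it decays at infinity, $A=0$. So some $F$ satisfies (ii) at $x$, and hence near $x$. By compactness a finite union of such sets works for all $x$. Discard the points that violate (iii).
\end{proof}

Let $f\colon M\to X$ be as in Theorem \ref{main}, and let $m=N-n\ge2$. Pull back the metric of $X$ by the normal exponential map to a neighbourhood of the zero section of the normal bundle, on which this map is a local diffeomorphism, and an embedding if $f$ is one. It suffices to isotope the zero section $M$ inside this neighbourhood.

Let $R$ be large and $\delta$ small. For $p\in M$ and $\ell>0$ take normal coordinates on $M$ at $p$ and a radially parallel orthonormal frame of the normal bundle. Dividing all coordinates by $\ell$ gives a chart $(x,\xi)\in\R^n\times\R^m$. There is a continuous $\ell_0\colon M\to(0,\infty)$ such that for $\ell\le\ell_0(p)$ the following holds. The chart is defined for $|x|\le10R$ and $|\xi|\le1$, and there the metric divided by $\ell^2$ and the normal connection are $\delta$-close in $C^{10}$ to the standard flat ones. We are free to decrease $\ell_0$. Put
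\[
\ell(p)=\inf_{p'}\big(\ell_0(p')+\delta\dist(p,p')\big).
\]
This is a positive $\delta$-Lipschitz function with $\ell\le\ell_0$. If $M$ is closed, we may take instead any constant $\ell\le\min\ell_0$. At $p$ we use the chart of scale $\ell(p)$.

Distances on $M$ now refer to the metric multiplied by $\ell^{-2}$. We write $o(1)$ for quantities which tend to zero with $\delta$ for fixed $R$, uniformly over all choices. Up to an error $o(1)$ in $C^4$, the transition maps between nearby charts are products of isometries of $\R^n$ and $\R^m$. Constants $c,C$ depend only on $n$ and $m$, provided $\delta$ is small in terms of $R$.

Let $\{p_j\}$ be a maximal $1$-separated subset of $M$. Fix a closed ball $\mathcal B\subset\mathcal E\otimes\R^m$ on which no coefficient $c_y\in\R^m$ vanishes, and a cut-off $\chi_0$ as in the proof of Proposition \ref{plane}. Given $\psi_j\in\mathcal B$, regard $\chi_0(|x|/R)\psi_j(x)$ as a section of the normal bundle by means of the chart at $p_j$. Let $u$ be the sum of these sections, and let $u_i$ be its expression in the chart at $p_i$.

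The bounds of Lemma \ref{cloud}(i) are summable over the net. Hence near each pole $y\in F$ of $\psi_i$, on a ball of fixed radius,
\begin{equation}\label{pole}
u_i=c_yG(\cdot-y)+v,\qquad c\le|c_y|\le C,\qquad\|v\|_{C^2}\le C .
\end{equation}
Fix $r_0>0$, depending only on $n$ and $m$, so small that the balls of radius $5r_0$ about the poles are disjoint, that \eqref{pole} holds on them, and that
\begin{equation}\label{dominate}
Q(u_i)\le-1\quad\text{for }2r_0\le|x-y|\le4r_0
\end{equation}
holds after $v$ has been flattened in $|x-y|\le4r_0$ so as to be affine on $|x-y|\le3r_0$. Let $\Omega_i$ be the ball $B_2$ in the chart at $p_i$, with the open $r_0$-balls about all poles removed. On the $r_0/2$-neighbourhood of $\Omega_i$ we have
\begin{equation}\label{bounds}
\|u_i\|_{C^3}\le C,\qquad|\Delta u_i|\le CR^{-1-n}+o(1).
\end{equation}
Indeed, up to $o(1)$ the Laplacian comes from the at most $CR^n$ terms which are being cut off, and each of these contributes $O(R^{-1-2n})$.

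\begin{prop}[Uniform non-degeneracy]\label{lll}
There are $R,\tau>0$, depending only on $n$ and $m$, such that for all small $\delta$ the $\psi_j\in\mathcal B$ can be chosen with $Q(u_i)\le-\tau^2/2$ on $\Omega_i$ for all $i$.
\end{prop}

\begin{proof}
Let $\tau>0$ be small. In each $\Omega_i\times S^{n-1}$ choose a $\tau$-dense set of at most $C\tau^{1-2n}$ pairs $(x,Y)$. By \eqref{bounds} there is a constant $C_1$ such that, if
\begin{equation}\label{event}
|\nabla^2u_i(x)(Y,\cdot)|\ge C_1\tau
\end{equation}
holds for the chosen pairs, then $|\nabla^2u_i(x)(Y,\cdot)|\ge\tau$ on all of $\Omega_i\times S^{n-1}$.

Pick the $\psi_j$ independently and uniformly in $\mathcal B$. Given $(x,Y)$, there is a net point $p_j$ at distance between $1$ and $3$ from $x$. Condition on all the other variables. Then $\nabla^2u_i(x)(Y,\cdot)\in\R^{nm}$ is an affine function of $\psi_j$. By Lemma \ref{cloud}(ii) and compactness, its linear part is surjective with a uniformly bounded right inverse. So \eqref{event} fails with probability at most $C\tau^{nm}\le C\tau^{2n}$.

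The event \eqref{event} depends only on those $\psi_j$ with $p_j$ within distance $3R$ of $p_i$. It is therefore mutually independent of all but $CR^n\tau^{1-2n}$ of the other events. For $\tau=cR^{-n}$ with $c$ small, the local lemma shows that any finite number of the conditions \eqref{event} can be met. They are closed conditions on the compact space $\prod_j\mathcal B$, so all of them can be met at once.

Fix $R$ so large, and then take $\delta$ so small, that \eqref{bounds} gives $|\Delta u_i|\le\tau/2$. The claim follows from Lemma \ref{algebra}(i).
\end{proof}

We can now prove the two theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{model}]
For small $s$, Proposition \ref{plane} gives a Ricci negative filling of the graph of $(sc_*G,0)$ over a ball, isotopic to a smooth graph. Outside the ball, the graph is a hypersurface of revolution of slope $\sigma=O(s)$. Its principal curvatures are some $\mu\ne0$, with multiplicity $n-1$, and $-(n-1)\mu/(1+\sigma^2)$. It is therefore Ricci negative wherever $\sigma^2<1/q$, which holds throughout for small $s$. A dilation turns the coefficient $sc_*$ into $1$.
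\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be given by Proposition \ref{lll}, and flatten the remainders $v$ in \eqref{pole}. Near a pole $y$ we then have $u_i=c_yG(\cdot-y)+l_y$ for $|x-y|\le3r_0$, with $l_y$ affine and uniformly bounded. Let $s>0$ be small. By \eqref{small}, \eqref{dominate} and Proposition \ref{lll}, the graph of $su$ outside the $2r_0$-balls about the poles is uniformly Ricci negative with respect to the Euclidean metric of a suitable chart.

At the pole $y$ take the submanifold of Theorem \ref{model}, dilate it by $(s|c_y|)^{1/(n-1)}$, and place it in $\R^n\times\R^m$ so that its end is the graph of $sc_yG(\cdot-y)$. The part which is not this graph, and the support of the isotopy in that theorem, shrink to a point as $s\to0$. Apply a rigid motion $T_s$ for the affine map $l_y$, as in the proof of Lemma \ref{fill}. Over $2r_0\le|x-y|\le3r_0$ the result is the graph of $s(u_i+O(s))$, and we join it there to the graph of $su_i$.

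The data $c_y$ and $l_y$ range over a compact set, so one value of $s$, depending only on $n$ and $m$, works at all poles. We obtain an embedded submanifold $M_1$. Each of its points lies in a chart in which, for the Euclidean metric, $\Ric\le-2c_0$ and $|\alpha|\le C_0/2$. Here $c_0,C_0>0$ depend only on $n$ and $m$, and in particular not on $\delta$. We now fix $\delta$ so small that, for the actual metric,
\[
\Ric\le-c_0\,\ell^{-2},\qquad|\alpha|\le C_0\,\ell^{-1}.
\]

Undoing the isotopies of Theorem \ref{model}, which take place in disjoint boxes about the poles, turns $M_1$ into the graph of a smooth section. This section contracts linearly to $M$. So $M$ is isotopic to $M_1$ by an isotopy which moves each point $p$ by at most $C\ell(p)$. Composing with the normal exponential map gives $f_t$. The required inequalities hold if $\ell_0$ was chosen small in terms of $\kappa$ and $\varepsilon$. For closed $M$ and large constant $\kappa$ we take $\ell=\sqrt{c_0/\kappa}$, which gives $|\alpha|^2\le(C_0^2/c_0)\kappa$.
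\end{proof}

\begin{thebibliography}{DOV}

\bibitem[BH]{BH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.

\bibitem[BF]{BF} A. P. Barreto and F. Fontenele, \emph{On complete hypersurfaces with negative Ricci curvature in Euclidean spaces}, Rev. Mat. Iberoam. \textbf{39} (2023), 1437--1442.

\bibitem[Br]{Br} R. Brooks, \emph{A construction of metrics of negative Ricci curvature}, J. Differential Geom. \textbf{29} (1989), 85--94.

\bibitem[Co]{Co} R. L. Cohen, \emph{The immersion conjecture for differentiable manifolds}, Ann. of Math. \textbf{122} (1985), 237--328.

\bibitem[DOV]{DOV} M. Dajczer, C.-R. Onti and Th. Vlachos, \emph{A class of Einstein submanifolds of Euclidean space}, arXiv:2103.00224.

\bibitem[Do]{Do} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

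\bibitem[EL]{EL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on $3$-chromatic hypergraphs and some related questions}, Infinite and finite sets, Vol. II, North-Holland, 1975, 609--627.

\bibitem[FH]{FH} L. A. Florit and B. Hanke, \emph{Scalar positive immersions}, arXiv preprint, October 2019.

\bibitem[GY]{GY} L. Z. Gao and S.-T. Yau, \emph{The existence of negatively Ricci curved metrics on three manifolds}, Invent. Math. \textbf{85} (1986), 637--652.

\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Ku]{Ku} N. H. Kuiper, \emph{On $C^1$-isometric imbeddings I}, Indag. Math. \textbf{17} (1955), 545--556.

\bibitem[Lo1]{Lo1} J. Lohkamp, \emph{Negatively Ricci curved manifolds}, Bull. Amer. Math. Soc. \textbf{27} (1992), 288--291.

\bibitem[Lo2]{Lo2} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. \textbf{140} (1994), 655--683.

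\bibitem[Mo]{Mo} J.-P. Mohsen, \emph{Construction of negatively curved complete intersections}, arXiv:1805.10411.

\bibitem[Na]{Na} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. \textbf{63} (1956), 20--63.

\bibitem[Ro]{Ro} \`E. R. Rozendorn, \emph{On complete surfaces of negative curvature $K\le-1$ in the Euclidean spaces $E_3$ and $E_4$}, Mat. Sb. \textbf{58(100)} (1962), 453--478.

\bibitem[Wa]{Wa} C. T. C. Wall, \emph{All $3$-manifolds imbed in $5$-space}, Bull. Amer. Math. Soc. \textbf{71} (1965), 564--567.

\end{thebibliography}

\end{document}
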